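\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\TT}{\mathbb{T}^3}
\newcommand{\RR}{\mathbb{R}^3}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Compressible Euler limit of the Boltzmann equation\\
for large data far from local equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\hrule

\begin{abstract}
We justify the compressible Euler limit of the hard-sphere Boltzmann equation on the three-dimensional torus for every nonnegative initial datum without vacuum in $H^s_x(L^2_k)$, where $s>\frac52$ and $k>5$ is the order of a polynomial weight in velocity. The datum may be arbitrarily large and arbitrarily far from local Maxwellians. We first show that, for small Knudsen number, the solution exists and is uniformly bounded on any compact interval of the lifespan of the Euler solution. We then prove that it depends continuously on the datum, uniformly in the Knudsen number. Finally, after subtraction of the initial layer, it converges to the Euler solution in the space of the data. The optimal rate in $L^2_x$ is obtained as well. No Hilbert expansion is used.
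\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the limit of small Knudsen number for the Boltzmann equation of a gas of hard spheres \cite{CIP}:
\begin{align}\label{B}
\left\{
\begin{array}{l}
\partial_tF+v\cdot\nabla_xF=\frac1\e Q(F,F),\qquad F|_{t=0}=F_0,\\[1ex]
Q(f,g)=Q^+(f,g)-\frac12(f\nu_g+g\nu_f),\qquad \nu_g(v)=\int_{\RR}|v-v_*|g(v_*)\,dv_*,\\[1ex]
Q^+(f,g)(v)=\frac1{4\pi}\int_{\RR}\int_{\mathbb S^2}|v-v_*|f(v')g(v'_*)\,d\omega\,dv_*.
\end{array}
\right.
\end{align}
Here $F(t,x,v)$ is the density of molecules at $x\in\TT$ with velocity $v\in\RR$, and $\e\in(0,1]$ is the Knudsen number. The velocities $v'$ and $v'_*$ are $\frac12(v+v_*)\pm\frac12|v-v_*|\omega$. Changing $\omega$ into $-\omega$ shows that $Q^+$ and $Q$ are symmetric.

Put $\phi=(1,v,\frac12|v|^2)$ and
$$U[f]=\int\phi f\,dv=\big(\rho,\ \rho u,\ \tfrac12\rho(|u|^2+3\theta)\big).$$
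We call $f$ \emph{microscopic} if $U[f]=0$. The collision operator takes microscopic values. To each $U$ in the open convex set $\Omega=\{\rho>0,\ \theta>0\}$ corresponds the Maxwellian
$$M(U)=\rho(2\pi\theta)^{-\frac32}e^{-|v-u|^2/(2\theta)},\qquad Q(M(U),M(U))=0.$$
Following T.-P. Liu, T. Yang and S.-H. Yu \cite{LYY}, we write $U=U[F]$ and $F=M(U)+G$. With $\T=\partial_t+v\cdot\nabla_x$ and $L_U=2Q(M(U),\cdot)$, equation \eqref{B} becomes
\begin{align}
&\partial_tU+\dv\mathcal F(U)=-\dv\Sigma(G),\label{mac}\\
&M'(U)\T U+\T G=\tfrac1\e\big(L_UG+Q(G,G)\big),\label{mic}
\end{align}
where $\Sigma(f)=\int v\otimes\phi\,f\,dv$ and $\mathcal F(U)=\Sigma(M(U))$. Dropping the extra stress and heat flux $\Sigma(G)$ leaves the full compressible Euler system of a monatomic gas,
\begin{align}\label{E}
\partial_t\bar U+\dv\mathcal F(\bar U)=0,\qquad \bar U|_{t=0}=U_0:=U[F_0].
\end{align}

{\bf Remark.} If $F_0$ is not a local Maxwellian, an initial layer appears in the time $\tau=t/\e$. It is governed by the homogeneous equation, in which $x$ is a parameter:
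\begin{align}\label{H}
\partial_\tau F^h=Q(F^h,F^h),\qquad F^h|_{\tau=0}=F_0,\qquad G^h:=F^h-M(U_0).
\end{align}

The passage from \eqref{B} to \eqref{E} is a classical part of Hilbert's sixth problem. T. Nishida \cite{Nishida} justified it on a short time interval for data that are analytic in $x$ and close to a global Maxwellian. S. Ukai and K. Asano \cite{UA} described the initial layer in that setting. R. Caflisch \cite{Caflisch} reached the lifespan of a smooth Euler flow by a truncated Hilbert expansion, for data prescribed by the expansion. M. Lachowicz \cite{Lachowicz} added an initial layer to this construction, under a smallness condition on the non-Maxwellian part of the data.

Later, Y. Guo, J. Jang and N. Jiang \cite{GJJ} controlled the remainder of the expansion by an $L^2$--$L^\infty$ method, for well-prepared data and temperatures of restricted oscillation. Y. Guo, F. Huang and Y. Wang \cite{GHW} extended this to the half-space. Results of this type supply the kinetic-to-fluid step in the derivation of the Euler equations from particles by Y. Deng, Z. Hani and X. Ma \cite{DHM}. For the Landau equation, R. Duan, D. Yang and H. Yu \cite{DYY} replaced the expansion by an energy method, for prepared data of small amplitude. One-dimensional flows with discontinuities are treated in \cite{Yu,HWWY}.

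Solutions with polynomial tails have been studied in other regimes. L. Arkeryd, R. Esposito and M. Pulvirenti \cite{AEP} and M. Gualdani, S. Mischler and C. Mouhot \cite{GMM} considered weakly inhomogeneous data. The papers \cite{BMM,Gervais} obtain the incompressible limit near a global Maxwellian.

As far as we know, it has remained open whether the Euler limit holds for a general large datum, even a smooth one, and whether it holds at the regularity $H^s$, $s>\frac52$, of the classical theory of \eqref{E}. We answer both questions affirmatively.

Our starting point is the work of Z. Luo, W. Luo and Z. Yin \cite{LLY} on the inviscid limit of the FENE dumbbell model. There, too, a kinetic unknown acts on a fluid through the divergence of a stress. That term loses a derivative, but it carries a small factor which pays exactly for recovering the derivative from the weak dissipation. The resulting bounds are uniform. The method of J. Bona and R. Smith \cite{BS} then gives convergence in the space of the data, as it does for the Navier--Stokes equations \cite{Masmoudi}.

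We apply this idea to $\dv\Sigma(G)$ in \eqref{mac}. The Gaussian part of $G$ loses no derivative, by the symmetry of $L_U$ in $L^2(M(U)^{-1}dv)$. The polynomial tail has no such symmetry. However, it has size $\e^{1/2}$ in $L^2_t$, and a derivative costs at most $\e^{-1}$ on frequencies $|\xi|\le\e^{-1}$. Since collisions absorb microscopic sources of size $\e^{-1/2}$, the powers of $\e$ cancel. On higher frequencies we regain the derivative from an auxiliary relaxation equation. This is Lemma \ref{corr}, the main new step. It yields a linear estimate, uniform in $\e$, around any Lipschitz local Maxwellian.

Some other ingredients are borrowed. The splitting of a solution into a Gaussian part and a tail goes back to \cite{Caflisch,AEP,GMM}. Lemma \ref{coll} is a form of the Povzner and Young inequalities in \cite{ACG,GMM}. The high-frequency argument in Lemma \ref{corr} is that of Y. Shizuta and S. Kawashima \cite{SK}. Differentiability of the homogeneous flow was exploited in \cite{MM} for a different purpose. We carry out the Bona--Smith argument with T. Tao's frequency envelopes, as presented in \cite{IT}.

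Section 2 fixes the notation and states the theorems, and Section 3 collects auxiliary lemmas. The linear estimates occupy Section 4. In Section 5 we construct solutions, first across the initial layer and then near local equilibrium. Section 6 contains the uniform continuity and the limit, and Section 7 the rate.

\section{Notations and main results}

Throughout, $k>5$ and $s>s_0>\frac52$ are fixed. Let $\la v\ra=(1+|v|^2)^{1/2}$ and $\|f\|_{L^p_m}=\|\la v\ra^mf\|_{L^p(\RR)}$. We use the spaces
$$V=L^2_k,\qquad V_\pm=L^2_{k\pm\frac12},$$
with norms $|\cdot|_V$ and $|\cdot|_\pm$. The scalar product of $V$ satisfies $|(f,g)_V|\le|f|_-|g|_+$. Since $k>5$, we have $V_-\hookrightarrow L^1_3$. The functional
$$\m(f)=\int f\,dv-\frac4k\int|f|\,dv$$
is Lipschitz on $V$, and it equals $(1-\frac4k)\int f\,dv$ when $f\ge0$. Given $U\in\Omega$, the microscopic part of $f$ is $f^\perp=f-M'(U)U[f]$.

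Let $\Lambda=(1-\Delta_x)^{1/2}$. We put
$$X^\sigma=H^\sigma(\TT;V),\qquad X^\sigma_\pm=H^\sigma(\TT;V_\pm),$$
with norms $\|\cdot\|_\sigma$ and $\|\cdot\|_{\sigma,\pm}$. On a time interval $I$, the space $E^\sigma_\e(I)=C(I;X^\sigma)\cap L^2(I;X^\sigma_+)$ carries the norm
$$\|f\|_{E^\sigma_\e}=\|f\|_{L^\infty(X^\sigma)}+\e^{-\frac12}\|f\|_{L^2(X^\sigma_+)},$$
and $E^\sigma=E^\sigma_1$.

Let $\chi$ be a smooth radial function with values in $[0,1]$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. The Littlewood--Paley operators are $S_n=\chi(2^{-n}D_x)$, $\Delta_{-1}=S_0$ and $\Delta_n=S_{n+1}-S_n$ for $n\ge0$.

Suppose that
\begin{align}\label{data}
F_0\in X^s,\qquad F_0\ge0,\qquad \int F_0(x,v)\,dv>0\quad\text{for all }x\in\TT.
\end{align}
Then $U_0\in H^s$ takes its values in $\Omega$. By the theory of symmetrizable hyperbolic systems \cite{Kato,Majda}, \eqref{E} has a unique maximal solution $\bar U\in C([0,T^*);H^s)\cap C^1([0,T^*);H^{s-1})$ with values in $\Omega$.

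\begin{theo}\label{th1}
Let $s>\frac52$ and $k>5$, let $F_0$ satisfy \eqref{data}, and let $0<T<T^*$. There is $\e_0>0$ such that, for $0<\e\le\e_0$, equation \eqref{B} has a unique solution $F^\e\in E^s([0,T])$. It is nonnegative, and $U^\e=U[F^\e]$ takes its values in $\Omega$. Moreover:

(1) (Uniform bounds): for a constant $C$ independent of $\e$,
$$\|F^\e\|_{L^\infty(0,T;X^s)}+\e^{-\frac12}\|F^\e-M(U^\e)\|_{L^2(0,T;X^s_+)}\le C.$$

(2) (Continuous dependence, uniformly in $\e$): for every $\beta>0$ there is $\beta'>0$ with the following property. If $\|\tilde F_0-F_0\|_s<\beta'$ and $0<\e\le\e_0$, then the solution $\tilde F^\e$ with datum $\tilde F_0$ exists on $[0,T]$, and
$$\|\tilde F^\e-F^\e\|_{L^\infty(0,T;X^s)}<\beta.$$

(3) (Euler limit): the layer in \eqref{H} satisfies $\|G^h(\tau)\|_s\to0$ as $\tau\to\infty$, and
$$\lim_{\e\to0}\ \sup_{0\le t\le T}\big\|F^\e(t)-M(\bar U(t))-G^h(t/\e)\big\|_s=0.$$
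In particular $U^\e\to\bar U$ in $C([0,T];H^s)$.
\end{theo}

\begin{rema}
Nothing is assumed on the size of $F_0-M(U_0)$ or on the oscillation of the density, velocity and temperature. By (2), the limit is the same for data $F_0^\e$ that converge to $F_0$ in $X^s$, however slowly. The theorem says nothing beyond $T^*$, and we do not claim that $k>5$ is optimal.
\end{rema}

\begin{theo}\label{th2}
In the setting of Theorem \ref{th1} there are $C,\lambda>0$ such that, for $0<\e\le\e_0$, $0\le t\le T$ and $0\le\sigma\le s$,
$$\|U^\e(t)-\bar U(t)\|_{H^\sigma}\le C\e^{1-\frac\sigma s},\qquad
\|F^\e(t)-M(\bar U(t))\|_\sigma\le C\big(\e+e^{-\lambda t/\e}\big)^{1-\frac\sigma s}.$$
\end{theo}

\begin{rema}
For $\sigma=0$ the order $\e$ in the second estimate is optimal. Indeed, suppose that $F^\e-M(\bar U)=o(\e)$ in $L^\infty(I;X^0)$ on an interval $I$. Then $\T F^\e=\e^{-1}Q(F^\e+M(\bar U),F^\e-M(\bar U))$ tends to zero in distributions. Hence $M(\bar U)$ is itself an exact solution of the Boltzmann equation on $I$.
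\end{rema}

\section{Preliminaries}

We begin with the collision operator. The explicit constant $\frac2k$ below allows us to use the same weight for data of every size.

\begin{lemm}\label{coll}
There is $C=C(k)$ such that
\begin{align}
\|Q^+(f,g)\|_{L^2}&\le C\|f\|_{L^2_1}\|g\|_{L^1_1},\label{q0}\\
|Q^+(f,g)|_-&\le\tfrac2k\big(|f|_+\|g\|_{L^1}+|g|_+\|f\|_{L^1}\big)+C|f|_-|g|_-,\label{q1}\\
|Q(f,g)|_-&\le C\big(|f|_+|g|_V+|f|_V|g|_+\big),\label{q2}\\
2(Q(\Phi,f),f)_V&\le-\m(\Phi)|f|_+^2+C|\Phi|_+|f|_-|f|_+.\label{q3}
\end{align}
\end{lemm}
\begin{proof}
We use the weak form
$$\int Q^+(f,g)\psi\,dv=\frac1{4\pi}\iiint|q|f(v)g(v_*)\psi(v')\,d\omega\,dv\,dv_*,\qquad q=v-v_*.$$
Let $(\vartheta,\varphi)$ be the polar angles of $\omega$ about $q$, and put $\kappa=\cos\frac\vartheta2$. Then $\frac{d\omega}{4\pi}=2\kappa\,d\kappa\frac{d\varphi}{2\pi}$. The vector $v'-v_*$ has length $\kappa|q|$ and makes the angle $\frac\vartheta2$ with $q$. For fixed $\kappa$ and $v_*$, rotation invariance and scaling therefore give
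$$\iint|\psi(v')|^2\,\frac{d\varphi}{2\pi}\,dq=\kappa^{-3}\|\psi\|_{L^2}^2.$$
By the Cauchy--Schwarz inequality in $(q,\varphi)$, for any $m\ge0$,
\begin{align}\label{young}
\frac1{4\pi}\iiint\kappa^m|f(v)g(v_*)\psi(v')|\,d\omega\,dv\,dv_*\le\frac2{m+\frac12}\|f\|_{L^2}\|g\|_{L^1}\|\psi\|_{L^2}.
\end{align}
The case $m=0$, together with $|q|\le2\la v\ra\la v_*\ra$, proves \eqref{q0}.

Now take $m=k-\frac12$. We have $\la v'\ra\le\kappa\la v\ra+3\la v_*\ra$. On the set $|v_*|\le|v|$, the mean value theorem gives
$$|q|\la v'\ra^m\le\kappa^m\la v\ra^{m+1}+C\la v\ra^m\la v_*\ra.$$
By \eqref{young}, this set contributes at most $\frac2k|f|_+\|g\|_{L^1}+C|f|_-\|g\|_{L^1_1}$ to $|Q^+(f,g)|_-$. On the complement we exchange $v$ and $v_*$, which leaves $v'$ unchanged. This proves \eqref{q1}.

Finally,
\begin{align}\label{nu}
\Big|\nu_g(v)-\la v\ra\int g\,dv_*\Big|\le C\|g\|_{L^1_1}\le C|g|_-.
\end{align}
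Estimates \eqref{q2} and \eqref{q3} follow from \eqref{q1}, \eqref{nu} and $|f|_V^2\le|f|_-|f|_+$.
\end{proof}

The next two lemmas are known. In the first one, the uniformity in $U$ follows by translating and dilating $v$.

\begin{lemm}\label{gap}\cite{CIP}
Let $\K\subset\Omega$ be compact, $U\in\K$ and $M=M(U)$. The operator $\mathsf L_U=M^{-1/2}L_UM^{1/2}$ is symmetric in $L^2$ and bounded from $L^2_{1/2}$ to $L^2_{-1/2}$. Its kernel is spanned by the components of $\phi M^{1/2}$. If $\mathsf P$ is the orthogonal projection onto the kernel, then
$$-\int g\,\mathsf L_Ug\,dv\ge c\|(I-\mathsf P)g\|_{L^2_{1/2}}^2.$$
The constants depend only on $\K$.
\end{lemm}

The range of $M'(U)$ is spanned by the components of $\phi M$. Hence $L_UM'(U)=0$ and $(M^{1/2}g)^\perp=M^{1/2}(I-\mathsf P)g$.

\begin{lemm}\label{hom}
Let $0\le f_0\in L^1_2\cap L^2$ with $f_0\ne0$. The equation $\partial_\tau f=Q(f,f)$ has a unique global nonnegative solution with datum $f_0$ that conserves mass, momentum and energy \cite{MW}. For all $\tau_0>0$ and $m\ge0$, it is bounded in $L^2_m$ on $[\tau_0,\infty)$ \cite{MV}. It converges to $M(U[f_0])$ in $L^1$ as $\tau\to\infty$ \cite{Mouhot}.
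\end{lemm}

We turn to estimates in the variable $x$.

\begin{lemm}\label{prod}
Let $b$ be a bounded bilinear map between Hilbert spaces, and let $\sigma\ge1$. For functions on $\TT$ with values in these spaces,
\begin{align*}
\|b(f,g)\|_{H^\sigma}&\le C\big(\|f\|_{H^\sigma}\|g\|_{H^{s_0-1}}+\|f\|_{H^{s_0-1}}\|g\|_{H^\sigma}\big),\\
\|\Lambda^\sigma b(f,g)-b(f,\Lambda^\sigma g)\|_{L^2}&\le C\big(\|f\|_{H^\sigma}\|g\|_{H^{s_0-1}}+\|f\|_{H^{s_0}}\|g\|_{H^{\sigma-1}}\big).
\end{align*}
For $b=Q$, with values in $V_-$, these estimates hold with the right-hand sides summed over the two pairs of spaces $(V_+,V)$ and $(V,V_+)$.
\end{lemm}
\begin{proof}
Expand in Fourier series and use
$$\la\xi+\xi'\ra^\sigma\le C(\la\xi\ra^\sigma+\la\xi'\ra^\sigma),\qquad
|\la\xi+\xi'\ra^\sigma-\la\xi'\ra^\sigma|\le C(\la\xi\ra^\sigma+\la\xi\ra\la\xi'\ra^{\sigma-1}).$$
The claims follow from $\ell^1*\ell^2\subset\ell^2$ and $\|\hat f\|_{\ell^1}\le C\|f\|_{H^{s_0-1}}$. For $Q$, apply \eqref{q2} to each pair of Fourier coefficients.
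\end{proof}

We shall also use Moser's composition estimates \cite{BCD}. We apply them for each fixed $v$, with constants that decay like a Gaussian in $v$. If $U$ takes its values in a compact set $\K\subset\Omega$, they give
\begin{align}\label{moser}
\|M(U)\|_{H^\sigma(L^2_m)}+\|M'(U)\|_{H^\sigma(L^2_m)}\le C\|U\|_{H^\sigma}\qquad(\sigma,m\ge0).
\end{align}
No additive constant is needed, because $\|U\|_{L^2}\ge c(\K)>0$. In the same way, $U\mapsto M(U)$ is locally Lipschitz from $H^s$ to $H^s(L^2_m)$. For the initial layer we need an infinite-dimensional version.

\begin{lemm}\label{comp}
Let $\Theta$ be a smooth map from an open set $\mathcal V\subset V$ to a Banach space $Y$. If $F_0\in X^s$ takes its values in $\mathcal V$, then
$$\sum_j2^{2js}\|\Delta_j\Theta(F_0)\|_{L^2(\TT;Y)}^2<\infty.$$
\end{lemm}
\begin{proof}
We follow Y. Meyer's telescoping argument; see \cite{BCD}. Fix an integer $m>s$. The derivatives of $\Theta$ up to order $m+1$ are bounded near the compact set $F_0(\TT)$, and $S_nF_0\to F_0$ uniformly. So, for $n_0$ large, $\Theta(F_0)=\Theta(S_{n_0}F_0)+\sum_{n\ge n_0}\Theta_n$, where
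$$\Theta_n=\Big(\int_0^1\Theta'(S_nF_0+y\Delta_nF_0)\,dy\Big)\Delta_nF_0.$$
The function $\Theta(S_{n_0}F_0)$ is smooth. Bernstein's inequalities are convolution estimates, so they hold for Banach-valued functions. With $c_n=2^{ns}\|\Delta_nF_0\|_0\in\ell^2$, they give $\|\partial_x^\alpha\Theta_n\|_{L^2(Y)}\le Cc_n2^{n(|\alpha|-s)}$ for $|\alpha|\le m$. Hence
$$2^{js}\|\Delta_j\Theta_n\|_{L^2(Y)}\le Cc_n2^{(j-n)s}\min(1,2^{(n-j)m}).$$
Summing in $n$ and using Young's inequality completes the proof.
\end{proof}

\begin{lemm}\label{euler}
Let $U$ and $\bar U$ be Lipschitz on $[0,T]\times\TT$, with values in a compact convex set $\K\subset\Omega$. Suppose that $U$ solves \eqref{mac} and $\bar U$ solves the Euler system. Then
$$\|U-\bar U\|_{L^\infty(L^2)}\le C\big(\|U(0)-\bar U(0)\|_{L^2}+\|G\|_{L^1(X^1)}\big),$$
where $C$ depends on $\K$, $T$ and the Lipschitz constants.
\end{lemm}
\begin{proof}
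The difference $W=U-\bar U$ satisfies
$$\partial_tW+\sum_i\mathcal F_i'(U)\partial_iW=-\sum_i\big(\mathcal F_i'(U)-\mathcal F_i'(\bar U)\big)\partial_i\bar U-\dv\Sigma(G).$$
The Hessian $S(U)$ of the entropy $\int M(U)\log M(U)\,dv$ is positive definite, and each $S(U)\mathcal F_i'(U)$ is symmetric \cite{Majda}. Multiply by $S(U)W$, integrate by parts and apply Gronwall's inequality.
\end{proof}

\section{Linear problem and a priori estimates}

For $a\in[0,1]$ let $\T_a=\partial_\tau+a\,v\cdot\nabla_x$. Two standard facts will be used throughout this section.

First, suppose that $f\in L^2(X^\sigma_+)$, $\T_af\in L^2(X^\sigma_-)+L^1(X^\sigma)$ and $f(0)\in X^\sigma$. Then $f$ is continuous in $X^\sigma$ on the closed time interval, and $\frac12\frac d{d\tau}\|f\|_\sigma^2=(\T_af,f)_{X^\sigma}$. This is the Lions--Magenes lemma on each Fourier mode, since $iv\cdot\xi$ is skew and maps $V_+$ to $V_-$.

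Second, each linear kinetic problem below is solved by projecting onto $\{|\xi|\le n,\ |v|\le n\}$ and passing to a weak limit. These projections are orthogonal for every scalar product that we use, so they preserve the energy estimates.

Our first estimate holds around large states, on the time scale of collisions.

\begin{lemm}\label{large}
Let $\sigma\ge s$, $a\in[0,1]$ and $I=[0,N]$. Assume that
\begin{align}\label{Phi}
\|\Phi\|_{E^\sigma(I)}\le K,\qquad \m(\Phi)\ge1/K\quad\text{on }I\times\TT.
\end{align}
For $f(0)\in X^\sigma$ and $h\in L^2(X^\sigma_-)$, the equation $\T_af=2Q(\Phi,f)+h$ has a unique solution in $E^\sigma(I)$. It satisfies
$$\|f\|_{E^\sigma}\le C_K\big(\|f(0)\|_\sigma+\|h\|_{L^2(X^\sigma_-)}\big),$$
with $C_K$ independent of $a$ and $N$.
\end{lemm}
\begin{proof}
By \eqref{q3} and the Sobolev embedding,
$$\tfrac12\tfrac d{d\tau}\|f\|_0^2+\tfrac1K\|f\|_{0,+}^2\le\big(C\|\Phi\|_{\sigma,+}\|f\|_0+\|h\|_{0,-}\big)\|f\|_{0,+}.$$
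Since $\int_I\|\Phi\|_{\sigma,+}^2\,d\tau\le K^2$, Gronwall's inequality gives uniqueness and the required bound for $\|f\|_{E^0}$. Next we apply $\Lambda^\sigma$ and use Lemma \ref{prod}:
$$\tfrac12\tfrac d{d\tau}\|f\|_\sigma^2+\tfrac1K\|f\|_{\sigma,+}^2\le\big(C\|\Phi\|_{\sigma,+}\|f\|_\sigma+CK\|f\|_{\sigma-1,+}+\|h\|_{\sigma,-}\big)\|f\|_{\sigma,+}.$$
By interpolation, $CK\|f\|_{\sigma-1,+}\le\frac1{2K}\|f\|_{\sigma,+}+C_K\|f\|_{0,+}$. A second application of Gronwall's inequality concludes.
\end{proof}

We return to the time $t$ of the fluid. The next lemma replaces a function with a polynomial tail by one with compact support in $v$. It keeps the moments of the stiff part of the source, and it loses neither a derivative nor a power of $\e$. Put
$$D(f,z,r)=\|f\|_{E^0_\e}+\e^{\frac12}\|z\|_{L^2(X^0_-)}+\|r\|_{L^1(X^0)}.$$

\begin{lemm}\label{corr}
Let $\T f=z+r$ on $[0,T]$, with $D(f,z,r)<\infty$. There are functions $w,z_1,r_1$, supported in $|v|\le1$ and depending linearly on $(f,z,r)$, such that
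$$\T w=z_1+r_1,\qquad U[z_1]=U[z],\qquad D(w,z_1,r_1)\le C\,D(f,z,r).$$
The estimate holds on every interval $[0,t]\subset[0,T]$, with $C=C(k)$.
\end{lemm}
\begin{proof}
Let $B$ be the unit ball of $\RR$. We define the Fourier coefficients in $x$.

\textbf{Step one. The frequencies $\e|\xi|\le1$.}
For $y\in V_-$, let $\Pi y$ be the product of $\mathbf 1_B$ and a polynomial of degree at most three, chosen so that $\Pi y$ and $y$ have the same moments up to order three. Since $V_-\hookrightarrow L^1_3$, the map $\Pi:V_-\to L^2(B)$ is bounded. Set
$$\hat w=\Pi\hat f,\qquad \hat r_1=\Pi\hat r,\qquad \hat z_1=\Pi\hat z+i(v\cdot\xi)\Pi\hat f-i\Pi\big((v\cdot\xi)\hat f\big).$$
Then $(\partial_t+iv\cdot\xi)\hat w=\hat z_1+\hat r_1$.

The components of $(v\cdot\xi)\phi$ have degree at most three. Hence $(v\cdot\xi)\Pi\hat f$ and $\Pi((v\cdot\xi)\hat f)$ both have the conserved moments $U[(v\cdot\xi)\hat f]$, and so $U[\hat z_1]=U[\hat z]$. Their norms are at most $C|\xi||\hat f|_+\le C\e^{-1}|\hat f|_+$. Therefore
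$$\e^{\frac12}|\hat z_1|_-\le C\big(\e^{\frac12}|\hat z|_-+\e^{-\frac12}|\hat f|_+\big).$$
The bounds for $\hat w$ and $\hat r_1$ are immediate.

\textbf{Step two. The frequencies $\e|\xi|>1$.}
Let $\Pi_0y$ be the linear combination of the components of $\mathbf 1_B\phi$ with $U[\Pi_0y]=U[y]$. On the complex space $L^2(B)$, $\Pi_0$ is an orthogonal projection. For a unit vector $e$, consider the bounded operator
$$J_e=iv\cdot e+I-\Pi_0\quad\text{on }L^2(B).$$
If $\operatorname{Re}\zeta\le0$, then $J_e-\zeta$ is a finite rank perturbation of an invertible operator. It is also injective. Indeed, $J_ey=\zeta y$ implies $\|(I-\Pi_0)y\|^2=\operatorname{Re}\zeta\,\|y\|^2\le0$. Then $(iv\cdot e-\zeta)y=0$, and so $y=0$.

Thus the spectrum of $J_e$ is a compact subset of $\{\operatorname{Re}\zeta>0\}$, and $\|\exp(-tJ_e)\|\le C\exp(-ct)$. By rotation invariance, the constants do not depend on $e$.

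Take $e=\xi/|\xi|$ and define
$$\partial_t\hat w+|\xi|J_e\hat w=\Pi_0\hat z,\quad \hat w(0)=0,\qquad
\hat z_1=\Pi_0\hat z-|\xi|(I-\Pi_0)\hat w,\qquad \hat r_1=0.$$
Again $(\partial_t+iv\cdot\xi)\hat w=\hat z_1$ and $U[\hat z_1]=U[\hat z]$. Duhamel's formula and Young's inequality give
$$|\xi|^{\frac12}\|\hat w\|_{L^\infty_t(L^2)}+|\xi|\,\|\hat w\|_{L^2_t(L^2)}+\|\hat z_1\|_{L^2_t(L^2)}\le C\|\hat z\|_{L^2_t(V_-)}.$$
Since $|\xi|^{-1}<\e$, this is the required bound. Summing the squares over $\xi$ finishes the proof.
\end{proof}

The following estimate is the basis of the rest of the paper.

\begin{prop}\label{unif}
Let $U:[0,T]\times\TT\to\K$, where $\K\subset\Omega$ is compact, and assume that $|\nabla_{t,x}U|\le\ell$. Let $f\in E^0([0,T])$ solve
\begin{align}\label{lin}
\T f-\tfrac1\e L_Uf=h+r,\qquad U[h]=0.
\end{align}
Then, with $C=C(\K,k)$,
$$\|f\|_{L^\infty(X^0)}+\e^{-\frac12}\|f^\perp\|_{L^2(X^0_+)}\le Ce^{C\ell T}\big(\|f(0)\|_0+\e^{\frac12}\|h\|_{L^2(X^0_-)}+\|r\|_{L^1(X^0)}\big).$$
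\end{prop}
\begin{proof}
Write $M=M(U)$ and $d_0=\|f(0)\|_0+\e^{1/2}\|h\|_{L^2(X^0_-)}$. We construct an approximate solution from an auxiliary source $\tilde r\in L^1(X^0)$, which is chosen in the last step. Put $d(t)=d_0+\int_0^t\|\tilde r\|_0\,dt'$. All norms in time are taken on $[0,t]$.

\textbf{Step one. The tail.}
By \eqref{q3}, $(L_Uy,y)_V\le-2c|y|_+^2+C|y|_-^2$. Let $A$ be the multiplication by $R\,\mathbf 1_{|v|\le R}$, with $R=R(\K,k)$ large. Then
\begin{align}\label{diss}
((L_U-A)y,y)_V\le-c|y|_+^2.
\end{align}
By Gronwall's inequality, this already shows that solutions of \eqref{lin} in $E^0$ are determined by their initial values. Let $f_1$ solve
$$\T f_1=z+\tilde r,\qquad z=\tfrac1\e(L_U-A)f_1+h,\qquad f_1(0)=f(0).$$
The energy estimate based on \eqref{diss} gives $\|f_1\|_{E^0_\e}\le Cd(t)$. Hence $D(f_1,z,\tilde r)\le Cd(t)$, by \eqref{q2}. Lemma \ref{corr} provides $w,z_1,r_1$ with $D(w,z_1,r_1)\le Cd(t)$. Moreover,
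\begin{align}\label{cancel}
U\big[\tfrac1\e Af_1+z_1\big]=U\big[\tfrac1\e Af_1+z\big]=U\big[\tfrac1\e L_Uf_1+h\big]=0.
\end{align}

\textbf{Step two. The Gaussian part.}
Let $g$ solve
$$\T g-\tfrac1\e\mathsf L_Ug=h_1+M^{-\frac12}r_1,\qquad g(0)=(M^{-\frac12}w)(0),$$
where
$$h_1=M^{-\frac12}\big(\tfrac1\e Af_1+z_1\big)-\tfrac1\e\mathsf L_U(M^{-\frac12}w).$$
The functions $Af_1$, $z_1$, $r_1$ and $w$ are supported in a fixed ball in $v$, on which $M^{-1/2}$ is bounded. So $\e^{1/2}\|h_1\|_{L^2_{t,x}(L^2_{-1/2})}\le Cd(t)$. By \eqref{cancel}, $h_1$ is orthogonal to the kernel of $\mathsf L_U$. Multiplying the equation by $g$ and using Lemma \ref{gap}, we obtain
$$\|g\|_{L^\infty_t(L^2_{x,v})}+\e^{-\frac12}\|(I-\mathsf P)g\|_{L^2_{t,x}(L^2_{1/2})}\le Cd(t).$$

Put $\tilde f=f_1-w+M^{1/2}g$. Then $\tilde f\in E^0$, $\tilde f(0)=f(0)$ and
\begin{align}\label{para}
\|\tilde f\|_{L^\infty(X^0)}+\e^{-\frac12}\|\tilde f^\perp\|_{L^2(X^0_+)}\le Cd(t).
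\end{align}
Combining the equations for $f_1$, $w$ and $g$ gives
$$\T\tilde f-\tfrac1\e L_U\tilde f=h+\tilde r+g\,\T M^{\frac12}.$$

\textbf{Step three. Removing the error.}
We have $|\T M^{1/2}|\le C\ell\la v\ra^3M^{1/2}$, and the weight of $V$ is polynomial. Hence
$$\|(g\,\T M^{\frac12})(t)\|_0\le C\ell\,d(t).$$
The function $g$ depends linearly on $(f(0),h,\tilde r)$. So the condition $\tilde r+g\,\T M^{1/2}=r$ is a linear equation of Volterra type for $\tilde r$, and Picard iteration solves it in $L^1(X^0)$. Its solution satisfies $d'(t)\le\|r(t)\|_0+C\ell\,d(t)$, whence
$$d(T)\le e^{C\ell T}\big(d_0+\|r\|_{L^1(X^0)}\big).$$
For this choice, $\tilde f=f$ by uniqueness, and \eqref{para} is the claim.
\end{proof}

Both Lemma \ref{large} and Proposition \ref{unif} apply in particular to functions that do not depend on $x$.

\section{Local well-posedness}

We first study
\begin{align}\label{fast}
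\T_aF=Q(F,F),\qquad F|_{\tau=0}=F_{\rm in}.
\end{align}
For $a=\e$ this is \eqref{B} in the time $\tau=t/\e$, and for $a=0$ it is \eqref{H}.

\begin{prop}\label{local}
Let $\sigma\ge s$ and $a\in[0,1]$.

(1) For each $K$ there are $\delta_K,C_K>0$, independent of $a$ and $N$, with the following property. If $\Phi$ satisfies \eqref{Phi} on $I=[0,N]$ and
$$d:=\|F_{\rm in}-\Phi(0)\|_\sigma+\|\T_a\Phi-Q(\Phi,\Phi)\|_{L^2(X^\sigma_-)}\le\delta_K,$$
then \eqref{fast} has a solution on $I$ with $\|F-\Phi\|_{E^\sigma}\le C_Kd$ and $\m(F)\ge\frac1{2K}$.

(2) If $F_{\rm in}\in X^\sigma$ and $\min_x\m(F_{\rm in})>0$, then \eqref{fast} has a local solution in $E^\sigma$. It extends beyond a finite time $N$ if its $E^\sigma([0,N))$ norm is finite and $\inf\m(F)>0$.

(3) A solution with $\m(F)>0$ is the only one in $E^s$ with its datum. It is nonnegative if $F_{\rm in}\ge0$.
\end{prop}
\begin{proof}
(1) The difference $f=F-\Phi$ has to solve
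$$\T_af=2Q(\Phi,f)+Q(f,f)-\big(\T_a\Phi-Q(\Phi,\Phi)\big).$$
Lemma \ref{prod} gives
\begin{align}\label{bil}
\|Q(f,g)\|_{L^2(X^\sigma_-)}\le C\|f\|_{E^\sigma}\|g\|_{E^\sigma}.
\end{align}
The claim follows from Lemma \ref{large} and the contraction principle in a small ball of $E^\sigma$.

(2) Take $\Phi=\mathbf 1_{|v|\le n}S_nF_{\rm in}$, independent of time, and fix $K>\|F_{\rm in}\|_\sigma+1+2/\min_x\m(F_{\rm in})$. Choosing first $n$ large and then $N$ small, we meet the hypotheses of (1). Under the continuation hypothesis, $\T_aF\in L^2(0,N;X^\sigma_-)$ by \eqref{bil}. So $F$ has a limit in $X^\sigma$ at time $N$, and we restart from it.

(3) The difference $f$ of two solutions $F_1,F_2$ satisfies $\T_af=2Q(\frac12(F_1+F_2),f)$. If $\m(F_1)>0$, then Lemma \ref{large} applies on a short interval after any time at which $F_1=F_2$. This proves uniqueness.

For the sign, write $F=F^{\rm p}-F^{\rm n}$, with $F^{\rm p}$ and $F^{\rm n}$ the positive and negative parts. Then $-Q^+(F,F)\le2Q^+(F^{\rm p},F^{\rm n})$. The chain rule is justified on $|v|\le n$, and we let $n\to\infty$. With \eqref{q1} and \eqref{nu}, it gives
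\begin{align*}
\tfrac12\tfrac d{d\tau}\|F^{\rm n}\|_0^2&\le\int_{\TT}\big(2Q^+(F^{\rm p},F^{\rm n})-\nu_FF^{\rm n},F^{\rm n}\big)_V\,dx\\
&\le-\inf\m(F)\,\|F^{\rm n}\|_{0,+}^2+C\|F\|_{s,+}\|F^{\rm n}\|_0\|F^{\rm n}\|_{0,+}.
\end{align*}
Gronwall's inequality yields $F^{\rm n}=0$.
\end{proof}

We can now cross the initial layer, with no smallness assumption.

\begin{prop}\label{layer}
Let $F_0$ satisfy \eqref{data}. Then $G^h\in E^s([0,\infty))$, and $\|G^h(\tau)\|_s\to0$ as $\tau\to\infty$. For each $N$ and all small $\e$, the solution of \eqref{B} exists on $[0,N\e]$, and
$$\lim_{\e\to0}\|F^\e(\e\,\cdot)-F^h\|_{E^s([0,N])}=0.$$
\end{prop}
\begin{proof}
Let $Y$ be the Banach space of microscopic functions $g\in L^2(0,\infty;V_+)$ with $\partial_\tau g\in L^2(0,\infty;V_-)$. It embeds in the space of continuous $V$-valued functions that vanish at infinity.

\textbf{Step one. A single homogeneous solution.}
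Let $0\le f_0\in V$ with $f_0\ne0$, and let $f$ be the solution in Lemma \ref{hom}. Put $M=M(U[f_0])$ and $g=f-M$. We claim that $g\in Y$.

Near $\tau=0$, $f$ coincides with the nonnegative, conservative solution given by Proposition \ref{local}. Afterwards it is bounded in every $L^2_m$. Hence $f\in C([0,\infty);V)\cap L^2_{\rm loc}([0,\infty);V_+)$, and $g(\tau)\to0$ in $L^1_1$. We have
$$\partial_\tau g+\nu_Mg=Q^+(f+M,g)-f\nu_g.$$
The right-hand side tends to zero in $L^2$ by \eqref{q0}, and $\nu_M\ge c>0$. So $g(\tau)\to0$ in $L^2$, and by interpolation in $V$.

Now use Proposition \ref{unif} with $\e=1$, $\ell=0$ and $h=Q(g,g)$. Uniformly in $N'>N$,
$$\|g\|_{L^2(N,N';V_+)}\le C|g(N)|_V+C\sup_{\tau\ge N}|g(\tau)|_V\,\|g\|_{L^2(N,N';V_+)}.$$
For $N$ large the last term is absorbed. Thus $g\in L^2(V_+)$, and the equation gives $\partial_\tau g\in L^2(V_-)$.

\textbf{Step two. Regularity in $x$.}
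Consider the map
$$(f_0,g)\longmapsto\big(g(0)-f_0+M(U[f_0]),\ \partial_\tau g-L_{U[f_0]}g-Q(g,g)\big).$$
It is smooth from $\{f_0\in V:U[f_0]\in\Omega\}\times Y$ to the space of microscopic pairs in $V\times L^2(0,\infty;V_-)$. At a zero given by Step one, its derivative in $g$ is
$$y\longmapsto\big(y(0),\ \partial_\tau y-2Q(M+g,y)\big).$$
This derivative is an isomorphism. Indeed, Lemma \ref{large} solves the corresponding Cauchy problem uniquely on each bounded interval, and the solution remains microscopic. On $[N,\infty)$, with $N$ large, the term $2Q(g,y)$ is absorbed in Proposition \ref{unif} by \eqref{bil}. Hence $y\in Y$.

By the implicit function theorem, the zero $g=\Theta(f_0)$ depends smoothly on $f_0$ near each nonnegative, nonzero element of $V$. After shrinking the neighbourhoods, all the corresponding solutions have $\m>0$. The local branches therefore agree, by Proposition \ref{local}(3). This defines a smooth map $\Theta$ on an open set containing $F_0(\TT)$, and $G^h(\cdot,x)=\Theta(F_0(x))$.

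Lemma \ref{comp} shows that $\sum_j\Delta_jG^h$ converges in $E^s([0,\infty))$. By dominated convergence, each term is continuous in $X^s$ and tends to zero as $\tau\to\infty$. This proves the assertions on $G^h$.

\textbf{Step three. Restoring the transport.}
We have $\m(F^h)=(1-\frac4k)\int F_0\,dv\ge c>0$. The functions $\Phi_n=S_nF^h$ converge to $F^h$ in $E^s([0,N])$, so for large $n$ they satisfy \eqref{Phi} with a single $K$. Also,
$$\T_\e\Phi_n-Q(\Phi_n,\Phi_n)=\big(S_nQ(F^h,F^h)-Q(\Phi_n,\Phi_n)\big)+\e\,v\cdot\nabla_x\Phi_n.$$
In $L^2(0,N;X^s_-)$, the first term tends to zero as $n\to\infty$ by \eqref{bil}, and the second is at most $C\e2^n$. Apply Proposition \ref{local}(1), and let first $\e\to0$ and then $n\to\infty$.
\end{proof}

After the layer, the solution is close to a local Maxwellian, but its distance from it need not tend to zero with $\e$. The next proposition treats such data, with no sign condition. Fix $T<T^*$, and let $\mathcal B_\delta$ be the closed ball of radius $\delta$ about $M(U_0)$ in $X^s$.

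\begin{prop}\label{near}
For every sufficiently small $\eta>0$ there are $\delta,\e_1>0$ such that the following holds for $\e\le\e_1$, with constants independent of $\e$ and of the data. For each $F_{\rm in}\in\mathcal B_\delta$, the Boltzmann equation has a solution $F=M(U)+G\in E^s([0,T])$ with datum $F_{\rm in}$ and with $\m(F)>0$. It satisfies
\begin{align}
\|U-\bar U\|_{L^\infty(H^{s_0})}+\|G\|_{E^{s_0}_\e}&\le\eta,\label{boot}\\
\|U-\bar U\|_{L^\infty(L^2)}+\|G\|_{E^0_\e}&\le C\big(\|F_{\rm in}-M(U_0)\|_0+\e^{\frac12}\big).\label{low}
\end{align}
If $\sigma\in\{s,s+1\}$ and $F_{\rm in}\in X^\sigma$, then
\begin{align}\label{high}
\|F\|_{L^\infty(X^\sigma)}+\|G\|_{E^\sigma_\e}\le C\|F_{\rm in}\|_\sigma.
\end{align}
Any two of these solutions satisfy
\begin{align}\label{lip}
\|F_1-F_2\|_{L^\infty(X^0)}\le C\|F_1(0)-F_2(0)\|_0.
\end{align}
\end{prop}
\begin{proof}
Let $\K\subset\Omega$ be a compact convex neighbourhood of $\bar U([0,T]\times\TT)$. For $\delta$ small, Proposition \ref{local} gives a local solution, and \eqref{boot} holds strictly for short times. We work on an interval $[0,t]\subset[0,T]$ on which \eqref{boot} holds.

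If $\eta$ is small, then $U$ takes its values in $\K$ and $\m(F)\ge c>0$. By \eqref{mac},
$$\|U\|_{H^{s_0}}+\|\partial_tU\|_{H^{s_0-1}}\le C.$$
So $U$ is Lipschitz, and Proposition \ref{unif} applies with a fixed constant. In this proof, $C$ never depends on $\eta$, $\delta$ or $\e$.

\textbf{Step one. The low norm.}
By \eqref{mac}, $U[\T M(U)]=-\dv\Sigma(G)$. Thus \eqref{mic} has the form \eqref{lin} for $f=G$, with
$$h=\tfrac1\e Q(G,G)-(\T M(U))^\perp,\qquad r=M'(U)\dv\Sigma(G).$$
By \eqref{q2} and \eqref{boot},
$$\e^{\frac12}\|h\|_{L^2(X^0_-)}\le C\eta\|G\|_{E^0_\e}+C\e^{\frac12},\qquad
\|r\|_{L^1(X^0)}\le C\|G\|_{L^1(X^1)}\le C\e^{\frac12}.$$
For $\eta$ small, Proposition \ref{unif} and Lemma \ref{euler} give \eqref{low}.

\textbf{Step two. The high norms.}
Let $\sigma\in\{s,s+1\}$, and suppose that $F\in E^\sigma([0,t])$. Put
$$f=M'(U)\Lambda^\sigma U+\Lambda^\sigma G,\qquad Z=\|U\|_{H^\sigma}+\|G\|_\sigma.$$
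Then $U[f]=\Lambda^\sigma U$ and $f^\perp=\Lambda^\sigma G$. In view of \eqref{moser}, the quantities $\|f\|_0$, $Z$ and $\|F\|_\sigma$ are comparable, and $Z\ge c>0$.

Apply $\Lambda^\sigma$ to \eqref{mic} and recall that $L_UM'(U)=0$. We obtain \eqref{lin} with
$$r=(\T M'(U))\Lambda^\sigma U-[\Lambda^\sigma,M'(U)]\T U,\qquad
\e h=[\Lambda^\sigma,L_U]G+\Lambda^\sigma Q(G,G).$$
The source $h$ is microscopic. Equation \eqref{mac} gives $\|\partial_tU\|_{H^{\sigma-1}}\le CZ$. By Lemma \ref{prod} and \eqref{moser},
$$\|r\|_0\le CZ,\qquad
\e\|h\|_{0,-}\le C\big(Z\|G\|_{s_0,+}+\|G\|_{s_0}\|G\|_{\sigma,+}+\|G\|_{\sigma-1,+}\big).$$
Let $\mathcal Z(t)=\sup_{[0,t]}Z+\e^{-1/2}\|G\|_{L^2(0,t;X^\sigma_+)}$. Proposition \ref{unif} and \eqref{boot} yield
$$\mathcal Z(t)\le CZ(0)+C\int_0^tZ\,dt'+C\eta\mathcal Z(t)+C\e^{-\frac12}\|G\|_{L^2(0,t;X^{\sigma-1}_+)}.$$
By interpolation between $X^\sigma_+$ and $X^0_+$, the last term is at most $\frac14\mathcal Z(t)+C\eta$. For $\eta$ small, Gronwall's inequality gives $\mathcal Z(t)\le CZ(0)$, which is \eqref{high}.

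\textbf{Step three. The lifespan.}
Interpolate between \eqref{low} and \eqref{high} with $\sigma=s$. The left-hand side of \eqref{boot} is then at most $C(\delta+\e^{1/2})^{1-s_0/s}$. This is less than $\eta/2$ if $\delta$ and $\e_1$ are small. By continuity in $t$ and Proposition \ref{local}(2), the solution exists on $[0,T]$ and satisfies \eqref{boot} there. If $F_{\rm in}\in X^{s+1}$, then Step two and Proposition \ref{local}(2) propagate this regularity up to $T$.

\textbf{Step four. Differences.}
Put $W=U_1-U_2$, $\Gamma=G_1-G_2$ and $f=M'(U_1)W+\Gamma$. Subtracting the two equations \eqref{mic}, we obtain \eqref{lin} with coefficient $U_1$ and
\begin{align*}
r&=(\T M'(U_1))W-\big(M'(U_1)-M'(U_2)\big)\T U_2,\\
\e h&=2Q\big(M(U_1)-M(U_2),G_2\big)+Q(G_1+G_2,\Gamma).
\end{align*}
By \eqref{q2} and \eqref{boot},
$$\|r\|_0\le C\|W\|_{L^2},\qquad
\e^{\frac12}\|h\|_{L^2(X^0_-)}\le C\eta\big(\|W\|_{L^\infty(L^2)}+\|\Gamma\|_{E^0_\e}\big).$$
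The quantities $\|f\|_0$, $\|W\|_{L^2}+\|\Gamma\|_0$ and $\|F_1-F_2\|_0$ are comparable, and $f^\perp=\Gamma$. Proposition \ref{unif} and Gronwall's inequality give \eqref{lip}.
\end{proof}

\section{Euler limit}

\textbf{The proof of Theorem \ref{th1}:}
Fix $\eta$, $\delta$ and $\e_1$ as in Proposition \ref{near}.

\textbf{Step one. Existence and uniform bounds.}
By Proposition \ref{layer}, there is $N_0$ such that $\|G^h(\tau)\|_s\le\delta/8$ for $\tau\ge N_0$. The same proposition gives $\e_0\le\e_1$ such that the following hold for $\e\le\e_0$:
\begin{itemize}
\item $F^\e(\e\,\cdot)$ satisfies \eqref{Phi} on $[0,N_0]$, with $\sigma=s$ and a fixed $K$;
\item $U^\e$ takes its values in $\K$ for $t\le N_0\e$;
\item $F^\e(N_0\e)\in\mathcal B_{\delta/4}$.
\end{itemize}
The equation is autonomous, so Proposition \ref{near} continues $F^\e$ up to the time $N_0\e+T$. The bound (1) follows from \eqref{Phi} and \eqref{moser} on $[0,N_0\e]$, and from \eqref{high} afterwards. Since $\m(F^\e)>0$ throughout, Proposition \ref{local}(3) gives uniqueness and $F^\e\ge0$.

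\textbf{Step two. High frequencies.}
Let $F$ be the solution with datum $F_{\rm in}\in\mathcal B_{\delta/2}$. There is $n_0$, depending only on $M(U_0)$ and $\delta$, such that $S_nF_{\rm in}\in\mathcal B_\delta$ for $n\ge n_0$. Let $F^{(n)}$ be the solution with this smoothed datum. We write $\Delta_nF=\Delta_n(F-F^{(n)})+\Delta_nF^{(n)}$. We estimate the first term by \eqref{lip}, and the second by \eqref{high} with $\sigma=s+1$:
$$2^{ns}\|\Delta_nF\|_{L^\infty(X^0)}\le C\big(2^{ns}\|(I-S_n)F_{\rm in}\|_0+2^{-n}\|S_nF_{\rm in}\|_{s+1}\big)\le Cc_n(F_{\rm in}),$$
where
$$c_n(f)=\sum_j2^{-|n-j|}2^{js}\|\Delta_jf\|_0.$$
Put $p_n(f)=(\sum_{j\ge n}c_j(f)^2)^{1/2}$. This is a seminorm on $X^s$. It satisfies $p_n(f)\le C\|f\|_s$, and $p_n(f)\to0$ as $n\to\infty$. We have shown that
\begin{align}\label{tail}
\|(I-S_n)F\|_{L^\infty(X^s)}\le Cp_n(F_{\rm in})\qquad(n\ge n_0,\ \e\le\e_1).
\end{align}

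\textbf{Step three. Continuous dependence, uniformly in $\e$.}
Let $F$ and $\tilde F$ have data in $\mathcal B_{\delta/2}$. We use \eqref{lip} for the low frequencies and \eqref{tail} for the high ones. For all $n\ge n_0$,
\begin{align}\label{cont}
\|\tilde F-F\|_{L^\infty(X^s)}\le C\big(p_n(F(0))+2^{ns}\|\tilde F(0)-F(0)\|_s\big).
\end{align}
We shall apply this with $F(0)=F^\e(N_0\e)$, so we first check that
\begin{align}\label{equi}
\lim_{n\to\infty}\ \sup_{0<\e\le\e_0}p_n\big(F^\e(N_0\e)\big)=0.
\end{align}
For $a\in[0,\e_0]$, let $\Psi_a\in E^s([0,N_0])$ be the solution of \eqref{fast} with datum $F_0$. The map $a\mapsto\Psi_a$ is continuous. To see this at a point $a'$, repeat Step three of Proposition \ref{layer} with $\Phi_n=S_n\Psi_{a'}$; the transport error is now at most $C|a-a'|2^n$. Hence $\{\Psi_a(N_0):0\le a\le\e_0\}$ is compact in $X^s$, and \eqref{equi} follows.

Now apply Proposition \ref{local}(1) on $[0,N_0]$ with $\Phi=\Psi_\e$. If $\|\tilde F_0-F_0\|_s$ is small, independently of $\e$, then $\tilde F^\e$ exists on $[0,N_0\e]$ and
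$$\sup_{t\le N_0\e}\|\tilde F^\e(t)-F^\e(t)\|_s\le C\|\tilde F_0-F_0\|_s.$$
In particular $\tilde F^\e(N_0\e)\in\mathcal B_{\delta/2}$, so $\tilde F^\e$ exists on $[0,T]$. By \eqref{cont},
$$\|\tilde F^\e-F^\e\|_{L^\infty(0,T;X^s)}\le C\big(p_n(F^\e(N_0\e))+2^{ns}\|\tilde F_0-F_0\|_s\big).$$
Choosing $n$ by \eqref{equi} and then $\beta'$ small proves (2).

\textbf{Step four. The limit.}
Since $M(\bar U)\in C([0,T];X^s)$, the numbers
$$\gamma_n=p_n(M(U_0))+\|(I-S_n)M(\bar U)\|_{L^\infty(0,T;X^s)}$$
tend to zero. For $F_{\rm in}\in\mathcal B_{\delta/2}$ and $n\ge n_0$, estimates \eqref{low} and \eqref{tail} give
\begin{align}\label{conv}
\|F-M(\bar U)\|_{L^\infty(X^s)}\le C\gamma_n+C2^{ns}\big(\|F_{\rm in}-M(U_0)\|_s+\e^{\frac12}\big).
\end{align}

Let $R^\e(t)=F^\e(t)-M(\bar U(t))-G^h(t/\e)$, and fix $N\ge N_0$. On $[0,N\e]$,
$$R^\e(t)=\big(F^\e(t)-F^h(t/\e)\big)+\big(M(U_0)-M(\bar U(t))\big).$$
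This tends to zero in $X^s$, uniformly in $t$, by Proposition \ref{layer}.

On $[N\e,T]$ we apply \eqref{conv} to the datum $F^\e(N\e)$, which converges to $M(U_0)+G^h(N)$. This compares $F^\e(t)$ with $M(\bar U(t-N\e))$. The shift in time disappears in the limit, by the uniform continuity of $M(\bar U)$. Hence
$$\limsup_{\e\to0}\|R^\e\|_{L^\infty(0,T;X^s)}\le C\gamma_n+C2^{ns}\sup_{\tau\ge N}\|G^h(\tau)\|_s,$$
with $C$ independent of $n$ and $N$. Let $N\to\infty$ and then $n\to\infty$. Since $U[G^h]=0$, the convergence of $U^\e$ follows as well. This proves (3). \hfill$\Box$

\section{The rate of convergence}

\textbf{The proof of Theorem \ref{th2}:}
By Theorem \ref{th1}(1) and interpolation, it suffices to treat $\sigma=0$ and small $\e$. We may therefore take $\eta$ in Proposition \ref{near} as small as we wish.

Let $F=M(U)+G$ be a solution given by that proposition. Since $\partial_tU=-U[v\cdot\nabla_xF]$, we have, with $b=-(v\cdot\nabla_xF)^\perp$,
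\begin{align*}
\partial_tG-\tfrac1\e L_UG&=\tfrac1\e Q(G,G)+b,\\
\partial_t\partial_iG-\tfrac1\e L_U\partial_iG&=\tfrac2\e Q(G,\partial_iG)+\tfrac2\e Q(\partial_iM(U),G)+\partial_ib.
\end{align*}
All the terms are microscopic, and
$$\|b\|_{1,-}\le C\|F\|_{2,+}\le C(1+\|G\|_{s,+}).$$

Put $\tilde G=e^{\lambda t/\e}G$ and $\tilde b=e^{\lambda t/\e}b$. The weight adds the microscopic sources $\frac\lambda\e\tilde G$ and $\frac\lambda\e\partial_i\tilde G$ to the two equations. For almost every fixed $x$, we apply Proposition \ref{unif} to them as spatially homogeneous equations with coefficient $U(\cdot,x)$. By \eqref{boot} and the Sobolev embedding,
$$\|G(\cdot,x)\|_{L^\infty(V)}+\e^{-\frac12}\|G(\cdot,x)\|_{L^2(V_+)}\le C\eta.$$
So the added sources, and the terms containing $Q(G,\tilde G)$ and $Q(G,\partial_i\tilde G)$, are absorbed if $\lambda$ and $\eta$ are small. We square the resulting estimates and integrate in $x$. On any interval $[0,t]$,
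\begin{align*}
\|\tilde G\|_{E^0_\e}&\le C\big(\|G(0)\|_0+\e^{\frac12}\|\tilde b\|_{L^2(X^0_-)}\big),\\
\|\nabla_x\tilde G\|_{E^0_\e}&\le C\big(\|G(0)\|_1+\|\tilde G\|_{E^0_\e}+\e^{\frac12}\|\tilde b\|_{L^2(X^1_-)}\big).
\end{align*}
By \eqref{high},
$$\|\tilde b\|_{L^2(0,t;X^1_-)}\le Ce^{\lambda t/\e}\big((\e/\lambda)^{\frac12}+\|G\|_{L^2(X^s_+)}\big)\le C\e^{\frac12}e^{\lambda t/\e}.$$
It follows that
\begin{align}\label{rate}
\|G(t)\|_1\le C\big(e^{-\lambda t/\e}+\e\big).
\end{align}

We apply this to $F^\e(N_0\e+\cdot)$. On $[0,N_0\e]$ the function $G^\e=F^\e-M(U^\e)$ is bounded in $X^s$. So $G^\e$ satisfies \eqref{rate} on all of $[0,T]$, with a larger constant, and $\|G^\e\|_{L^1(0,T;X^1)}\le C\e$.

By Theorem \ref{th1}(1) and \eqref{mac}, $U^\e$ is Lipschitz uniformly in $\e$. It takes its values in $\K$, and $U^\e(0)=\bar U(0)$. Lemma \ref{euler} gives $\|U^\e-\bar U\|_{L^\infty(L^2)}\le C\e$. Finally,
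$$\|F^\e(t)-M(\bar U(t))\|_0\le C\|U^\e(t)-\bar U(t)\|_{L^2}+\|G^\e(t)\|_0\le C\big(\e+e^{-\lambda t/\e}\big).$$
This proves Theorem \ref{th2}. \hfill$\Box$

\end{document}
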